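\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Zc}{\mathcal Z}
\newcommand{\Vc}{\mathcal V}
\newcommand{\e}{\varepsilon}
\newcommand{\jy}{\langle y\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\title[Blowup for the supercritical Ginzburg--Landau equation]{Construction and stability of blowup solutions for the complex Ginzburg--Landau equation in the supercritical range}
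\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35Q56, 35B44; Secondary 35B35, 35C06}
\keywords{Blowup profile, self-similar solution, stability, complex Ginzburg--Landau equation}

\begin{document}

\begin{abstract}
We consider the complex Ginzburg--Landau equation
$$\partial_tu=(1+i\beta)\Delta u+(1+i\delta)|u|^{p-1}u+\gamma u$$
in $\R^N$. We prove that for all $N\ge1$, $p>1$ and all real $\beta,\delta,\gamma$, some smooth compactly supported data lead to blowup at exactly one point, with an explicit profile. This answers the existence question in the supercritical range $p-\delta^2-\beta\delta(p+1)<0$, where such solutions had been constructed only for $\beta=0$. We then show that stable blowup continues into this range and changes its nature there. Near an explicit part of the critical curve, an open set of data blows up along a nonconstant, exactly self-similar solution, with no logarithmic correction. Both proofs reduce the problem to a finite dimensional one. They rest on the fact that the linearized operator, which is not self-adjoint, acts triangularly on polynomials.
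\end{abstract}

\maketitle

\section{Introduction.}

We study finite time blowup for the equation
\begin{equation}\label{CGL}
\partial_tu=(1+i\beta)\Delta u+F(u)+\gamma u,\qquad F(u)=(1+i\delta)|u|^{p-1}u,\qquad u(0)=u_0,
\end{equation}
where $u(t):\R^N\to\mathbb C$, $p>1$ and $\beta,\delta,\gamma\in\R$. The cubic case goes back to the work of Stewartson and Stuart \cite{SS} on plane Poiseuille flow. Equation \eqref{CGL} is locally well posed in $L^\infty(\R^N)$. If the maximal time $T$ is finite, then $\|u(t)\|_\infty\to\infty$ as $t\to T$. We call $x_0$ a \emph{blowup point} if $u$ is unbounded in every neighborhood of $(x_0,T)$. Throughout the paper,
$$\alpha=\frac1{p-1},\qquad a=\alpha(1+i\delta),\qquad \kappa=\alpha^\alpha,\qquad \flat=p-\delta^2-\beta\delta(p+1).$$
For $\gamma=0$, the function $\kappa(T-t)^{-a}$ is a solution which does not depend on $x$. The question is whether \emph{localized} data can blow up too. A localized solution rotates faster where it is larger, and the resulting phase gradients increase the dissipation.

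\medskip
When $\beta=\delta=0$, we have the semilinear heat equation. Its blowup profiles were constructed by Herrero and Vel\'azquez \cite{HV} and by Bricmont and Kupiainen \cite{BK}. Merle and Zaag \cite{MeZ} proved the stability of the profile with a logarithmic correction. When $\beta=\delta$, there is still an energy, and it gives blowup criteria, see Cazenave, Dickstein and Weissler \cite{CDW}. In general neither an energy nor a comparison principle is available, and the known results depend on the sign of $\flat$.

\smallskip
\noindent$\bullet$ \emph{The subcritical range $\flat>0$.} Zaag \cite{Z} (for $\beta=0$) and Masmoudi and Zaag \cite{MaZ} constructed a stable solution with
$$(T-t)^\alpha|u(x,t)|\sim\kappa\Big(1+\frac{p-1}{4\flat}\,\frac{|x|^2}{(T-t)|\log(T-t)|}\Big)^{-\alpha}.$$
Chen, Hou, Nguyen and Wang \cite{CHNW} gave another proof in all dimensions.

\noindent$\bullet$ \emph{The critical curve $\flat=0$.} Nouaili and Zaag \cite{NZ} (for $\beta=0$) and Duong, Nouaili and Zaag \cite{DNZ1} obtained a similar profile, with $|\log(T-t)|^{1/2}$ in place of $|\log(T-t)|$.

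\noindent$\bullet$ \emph{The supercritical range $\flat<0$.} The profile above is now singular. Formal and numerical studies can be found in Hocking and Stewartson \cite{HS} and in Popp, Stiller, Kuznetsov and Kramer \cite{PSKK}. The closest rigorous result is due to Duong, Nouaili and Zaag \cite{DNZ2}, who constructed flat blowup solutions for $\beta=0$ and every $\delta$. They point out that, for a general fixed $\beta$, the existence of blowup for large $|\delta|$ is open. To our knowledge, no stable blowup regime has been established when $\flat<0$.

\smallskip
Self-similar solutions have also been studied near the Schr\"odinger limit, see Plech\'a\v c and \v Sver\'ak \cite{PS}, Budd, Rottsch\"afer and Williams \cite{BRW}, and the computer-assisted work of Dahne and Figueras \cite{DF}. They come from self-focusing, which is not the mechanism considered here.

\medskip
Our first result answers the existence question for all values of the parameters.

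\begin{theorem}[Single point blowup for all parameters]\label{th1}
Let $N\ge1$, $p>1$ and $\beta,\delta,\gamma\in\R$. Let $k\ge2$ be an integer, and let $H$ be a homogeneous polynomial of degree $2k$ which is positive on $\R^N\setminus\{0\}$. There is $\eta>0$ such that, for every small $T>0$, there is $u_0\in C_c^\infty(\R^N)$ whose solution has the following properties.

\noindent$(i)$ It blows up at time $T$, and the origin is its only blowup point.

\noindent$(ii)$ For all $t\in[0,T)$,
\begin{equation}\label{asy1}
\Big\|(T-t)^{a}u(x,t)-\kappa\Big(1+\frac{H(x)}{T-t}\Big)^{-a}\Big\|_{L^\infty(\R^N)}\le C(T-t)^\eta .
\end{equation}
\end{theorem}

\begin{remark}
The data are given by \eqref{data}. They contain finitely many parameters which must be tuned, and we do not claim that these solutions are stable.
\end{remark}

Our second result gives stable blowup in the supercritical range. Set
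\begin{equation}\label{defD}
D=D(\beta,\delta)=4(p\beta+\delta)^2+N(p-1)\beta\big((2p+1)\beta+3\delta\big).
\end{equation}

\begin{theorem}[Stable self-similar blowup beyond the critical curve]\label{th2}
Let $N\ge1$, $p>1$, and let $(\beta_0,\delta_0)$ be a point where $\flat=0$ and $D>0$. The following holds for all $(\beta,\delta)$ close enough to $(\beta_0,\delta_0)$ such that $\flat<0$.

\noindent$(i)$ There are $\mu\in\R$ and a nonconstant radial function $U\in C^2(\R^N)$ such that
\begin{equation}\label{prof}
(1+i\beta)\Delta U-\tfrac12y\cdot\nabla U-(a+i\mu)U+F(U)=0,\qquad \sup_y\ \jy^{2\alpha}\big(|U|+\jy|\nabla U|\big)<\infty .
\end{equation}
Moreover $|\mu|+\|U-\kappa(1+\e|y|^2)^{-a}\|_\infty=O(\e)$, where
$$\e=\frac{(p-1)|\flat|}{2(1+\delta^2)D}\,\big(1+O(|\flat|)\big).$$

\noindent$(ii)$ For every $\gamma\in\R$, there are $\eta>0$ and an open set $\mathcal O\subset L^\infty(\R^N)$, containing functions of $C_c^\infty(\R^N)$, with the following property. If $u_0\in\mathcal O$, the solution blows up at a finite time $T$ and at a single point $x_0$. For some $\omega\in\R$,
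\begin{equation}\label{asy2}
\Big\|e^{-i\omega}(T-t)^{a+i\mu}u\big(x_0+y\sqrt{T-t},t\big)-U(y)\Big\|_{L^\infty(\R^N)}\le C(T-t)^\eta .
\end{equation}
The time $T$ and the point $x_0$ depend continuously on $u_0\in\mathcal O$.
\end{theorem}

\begin{remark}
The condition $D>0$ holds in every dimension on the part of the critical curve where $\beta\delta\ge0$. This includes the points $\beta=0$, $\delta^2=p$. For $N=1$ and $\flat=0$, one finds
$$\delta^2(p+1)^2D=\big(p(2p-1)-(p-2)\delta^2\big)\big(p(3p+1)+(p+3)\delta^2\big).$$
The condition then reads $(p-2)\delta^2<p(2p-1)$, which is the restriction met in \cite{DNZ1}. It covers the whole curve when $p\le2$.
\end{remark}

\begin{remark}
For the stable solutions of \cite{MaZ,NZ,DNZ1}, the rescaled modulus tends to the constant $\kappa$ in the regions $|x-x_0|\le R\sqrt{T-t}$. In \eqref{asy2} the limit is not constant. Thus stable blowup ceases to follow the ordinary differential equation when the critical curve is crossed.
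\end{remark}

\begin{remark}
Theorem \ref{th2} is restricted to a neighborhood of the critical curve. It leaves open the conjecture of \cite{PSKK}, recalled in \cite{DNZ2}, that generic solutions do not blow up when $\beta=0$ and $|\delta|$ is large.
\end{remark}

We now describe the method. We take our main idea from the work of Ghoul, Nguyen and Zaag \cite{GNZ} on a parabolic system with two different diffusivities, which builds on \cite{BK,MeZ,MaZ}. When the diffusion matrix does not commute with the linearized reaction, the linearized operator is not self-adjoint. It still preserves polynomials and acts triangularly on them, so its eigenvalues there do not depend on the diffusion. One then splits the solution into a polynomial of high degree, a remainder in a weighted $L^\infty$ space, and an outer part. The nonnegative modes are handled by a topological argument.

Three further points are needed here.
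\begin{itemize}
\item[(i)] We measure the three parts in a norm adapted to the width $1/\lambda$ of the profile. In this norm the linear estimates are uniform as $\lambda\to0$, and the sign of $\flat$ plays no role (Proposition \ref{prop:dyn}). They apply both when $\lambda$ decays exponentially and when $\lambda$ is a small constant.
\item[(ii)] The first case gives Theorem \ref{th1}. The use of flat profiles to avoid the condition on $\flat$ is the idea of \cite{DNZ2}.
\item[(iii)] In the second case we look for a nonzero equilibrium of the equation for the null modes. Its quadratic term vanishes with $\flat$ and can be balanced by the cubic term, which governs the critical case in \cite{NZ,DNZ1}. We turn this equilibrium into an exact profile and locate its small eigenvalues. For this we use amplitude and phase variables, as in \cite{CHNW}.
\end{itemize}

In Section \ref{s2} we derive the profiles formally. Section \ref{s3} introduces the norm and states the technical results. Theorem \ref{th1} is deduced from them in Section \ref{s4}, and they are proved in Section \ref{s5}. Section \ref{s6} contains the proof of Theorem \ref{th2}.

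\section{A formal analysis.}\label{s2}

The numbered formulas of this section are exact, and they will be used in the proofs. Given $T$ and $\mu\in\R$, let
\begin{equation}\label{sim}
u(x,t)=(T-t)^{-a-i\mu}w(y,s),\qquad y=\frac{x}{\sqrt{T-t}},\qquad s=-\log(T-t).
\end{equation}
Then
\begin{equation}\label{eqw}
\partial_sw=\Hc w-(a+i\mu)w+F(w)+\gamma e^{-s}w,\qquad \Hc=(1+i\beta)\Delta-\tfrac12y\cdot\nabla .
\end{equation}
For an integer $k\ge1$ and a constant $\lambda_0>0$, we set
\begin{equation}\label{xi}
\sigma=\frac1{2k},\qquad \lambda(s)=\lambda_0e^{-(\frac12-\sigma)s},\qquad \xi=\lambda y,\qquad\e=\lambda^2 .
\end{equation}
Take $\gamma=0$. Where $w\neq0$, write $w=\kappa v^{-a}e^{i\varphi}$ with $v>0$ and $\varphi\in\R$. We divide \eqref{eqw} by $w$ and decompose in the real basis $(a,i)$ of $\mathbb C$. In the variables $(\xi,s)$, this gives
\begin{equation}\label{vphi}
\partial_sv=v-1-\sigma\xi\cdot\nabla v+\e\Nc_1(v,\varphi),\qquad
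\partial_s\varphi=-\mu-\sigma\xi\cdot\nabla\varphi+\e\Nc_2(v,\varphi),
\end{equation}
where
\begin{align}
\Nc_1&=(1-\beta\delta)\Delta v-\alpha\flat\frac{|\nabla v|^2}{v}-2(\beta+\delta)\nabla v\cdot\nabla\varphi+\frac\beta\alpha v\Delta\varphi+\frac v\alpha|\nabla\varphi|^2,\label{N1}\\
\Nc_2&=-\frac{c_1}2\frac{\Delta v}{v}+\frac{c_2}4\frac{|\nabla v|^2}{v^2}+(1+\beta\delta)\Delta\varphi-2\alpha(1+\delta^2)\frac{\nabla v\cdot\nabla\varphi}{v}+(\delta-\beta)|\nabla\varphi|^2,\label{N2}
\end{align}
with $c_1=2\alpha\beta(1+\delta^2)$ and $c_2=4\alpha^2(1+\delta^2)(p\beta+\delta)$.

For $\e=\mu=0$, system \eqref{vphi} has the stationary solution $(1+H,0)$ whenever $H$ is homogeneous of degree $2k$. If $k\ge2$, then $\e$ decays exponentially, and we expect this solution to persist whatever the value of $\flat$. This is Theorem \ref{th1}.

Now let $k=1$, so that $\e$ is constant, and write $\Lambda=\frac12\xi\cdot\nabla$. For a symmetric matrix $B$, set $Q_B=B\xi\cdot\xi$ and
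$$\varphi_B=c_1(\tr B)\log(1+Q_B)+c_2\frac{Q_{B^2}}{1+Q_B}.$$
Then
\begin{equation}\label{idphi}
\Lambda\varphi_B=\Nc_2(1+Q_B,0)+c_1\tr B .
\end{equation}
So the phase which goes with $v=1+Q_B$ is $\e\varphi_B$ at first order. Let $[\,\cdot\,]_2$ denote the quadratic term of the Taylor expansion at $\xi=0$. From
$$\Delta(Q_BQ_{B^j})=2(\tr B)Q_{B^j}+2(\tr B^j)Q_B+8Q_{B^{j+1}},\qquad j=1,2,$$
we get
\begin{align*}
[\nabla Q_B\cdot\nabla\varphi_B]_2&=4c_1(\tr B)Q_{B^2}+4c_2Q_{B^3},\\
[(1+Q_B)\Delta\varphi_B]_2&=-(4c_1+2c_2)(\tr B)Q_{B^2}-8c_2Q_{B^3}.
\end{align*}
Therefore
\begin{equation}\label{idB}
\big[\Nc_1(1+Q_B,\e\varphi_B)\big]_2=-4\alpha\flat\,Q_{B^2}-\e\big(k_1(\tr B)Q_{B^2}+k_2Q_{B^3}\big)+O(\e^2).
\end{equation}
Here the error comes from the last term of \eqref{N1} and is polynomial in $B$, and
\begin{equation}\label{k12}
\begin{gathered}
k_1=8\alpha\beta(1+\delta^2)\big((2p+1)\beta+3\delta\big),\qquad k_2=32\alpha^2(1+\delta^2)(p\beta+\delta)^2,\\
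k_2+Nk_1=8\alpha^2(1+\delta^2)D .
\end{gathered}
\end{equation}
For $\flat=O(\e)$, this suggests that the null modes obey
$$B'\approx-\e B^2\big(4\alpha\flat+\e k_1\tr B+\e k_2B\big).$$
The identity matrix is an equilibrium when $4\alpha\flat+\e(k_2+Nk_1)=0$. It is stable if $k_2$ and $k_2+Nk_1$ are positive. On the critical curve $p\beta+\delta=(p^2+\delta^2)/(\delta(p+1))\ne0$, so $k_2>0$ there. This leads to Theorem \ref{th2}.

\section{Formulation of the problem.}\label{s3}

We identify $\mathbb C$ with $\R^2$, so that $F'(z)$ is a real $2\times2$ matrix. Fix $k\ge1$ and a homogeneous polynomial $H$ of degree $2k$, positive away from the origin. Put
$$v_0=1+H(\xi),\qquad U_0=\kappa v_0^{-a},\qquad W=F'(U_0),\qquad \bar p=\min\{p,2\}.$$
The matrix $W$ is smooth and tends to zero at infinity. Functions of $\xi$ are regarded as functions of $y$ through \eqref{xi}. By \eqref{eqw}, the function $q=w-U_0$ solves
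\begin{equation}\label{eqq}
\partial_sq=\Lc q+R(q)+(1+i\beta)\lambda^2\Delta_\xi U_0+(\gamma e^{-s}-i\mu)(U_0+q),
\end{equation}
where
$$\Lc=\Hc-a+W(\lambda y),\qquad R(q)=F(U_0+q)-F(U_0)-Wq .$$
We also write $\Lc=\Hc+\Mc+V$, with $V=W-W(0)$ and $\Mc z=(W(0)-a)z=(1+i\delta)\re z$. The operators $\Hc$ and $\Mc$ do not commute unless $\beta=0$.

Set
$$C_\beta=(1+\beta^2)^{N/4},\qquad K_0=C_\beta\sqrt{1+\delta^2},\qquad K_1=C_\beta\|W\|_\infty/\sigma .$$
We fix an integer $M$ such that
\begin{equation}\label{M}
M\ge10,\qquad M\ge K_1,\qquad \sigma(M+1)\ge K_0+\alpha/2 .
\end{equation}
In Sections \ref{s3} and \ref{s5}, all constants are independent of $\lambda\in(0,1]$ and locally uniform in $(\beta,\delta)$.

\medskip
\noindent$\bullet$ \textbf{The operator on polynomials.} Let $\Pc$ be the space of complex polynomials of degree at most $M$, and let $T_M$ denote the Taylor polynomial of degree $M$ at $\xi=0$. For $P\in\Pc$, define
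$$\Ac P=-\sigma\xi\cdot\nabla P-aP+T_M(WP).$$
For real polynomials $X,Y$ of degree at most $M$, define
$$J(X,Y)=T_M\Big(U_0\Big(-a\frac X{v_0}+iY\Big)\Big).$$

\begin{lemma}[Diagonalization of $\Ac$]\label{lem:diag}
The map $J$ is a real linear isomorphism onto $\Pc$, and
$$\Ac J(X,Y)=J\big(X-\sigma\xi\cdot\nabla X,\,-\sigma\xi\cdot\nabla Y\big).$$
In particular $J(\xi^n,0)$ and $J(0,\xi^n)$, for $|n|\le M$, form a basis of eigenvectors of $\Ac$, with eigenvalues $1-\sigma|n|$ and $-\sigma|n|$.
\end{lemma}

\begin{proof}
The first claim holds because $U_0(0)\ne0$, $v_0(0)=1$ and $(a,i)$ is a real basis of $\mathbb C$. For the second, linearize \eqref{vphi} with $\e=\mu=0$ at $(v_0,0)$. No operation involved lowers the degree, so we may apply $T_M$.
\end{proof}

We give $\Pc$ the Euclidean norm $|\cdot|$ in which this basis is orthonormal.

\medskip
\noindent$\bullet$ \textbf{Decomposition of the solution.} Let $\Bc$ be the space with norm $\|q\|_\Bc=\|\jy^{-M-1}q\|_\infty$. Let $\Pi$ be the orthogonal projection onto $\Pc$ in $L^2(e^{-|y|^2/4}dy)$. It is bounded on $\Bc$. For $q\in L^\infty$, we define $\theta=\theta[q]\in\Pc$ and $q_-$ by
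$$\Pi q(y)=\theta(\lambda y),\qquad q_-=q-\Pi q .$$
We then set
$$\zeta[q]=\lambda^{-M-1}\|q_-\|_\Bc,\qquad [q]_\lambda=\zeta[q]+\|q\|_\infty,\qquad \|q\|_\lambda=|\theta[q]|+[q]_\lambda .$$
For fixed $\lambda$, the norm $\|\cdot\|_\lambda$ is equivalent to $\|\cdot\|_\infty$. The same notation is used for matrix valued functions.

\begin{lemma}[Properties of the norm]\label{lem:norm}
\noindent$(i)$ Let $P\in\Pc$. If $|q(y)-P(\lambda y)|\le E(\lambda\jy)^{M+1}$ on $\R^N$, then $|\theta[q]-P|\le C\lambda E$ and $\zeta[q]\le CE$. If the bound holds only for $|\lambda y|\le1$, these conclusions hold with $E+|P|+\|q\|_\infty$ in place of $E$.

\noindent$(ii)$ If $g=g(\xi)$ is bounded and of class $C^{M+1}$ on $\{|\xi|\le1\}$, then $\|g\|_\lambda\le C(g)$ and $|\theta[g]-T_Mg|\le C(g)\lambda$. Also, $\|q_1q_2\|_\lambda\le C\|q_1\|_\lambda\|q_2\|_\lambda$.

\noindent$(iii)$ There is $c>0$ such that, for $\|q_1\|_\lambda,\|q_2\|_\lambda\le c$,
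\begin{gather*}
\|F'(U_0+q_1)-W\|_\lambda\le C\|q_1\|_\lambda^{\bar p-1},\\
\|R(q_1)-R(q_2)\|_\lambda\le C\big(\|q_1\|_\lambda+\|q_2\|_\lambda\big)^{\bar p-1}\|q_1-q_2\|_\lambda .
\end{gather*}
\end{lemma}

The next proposition is the main technical result.

\begin{proposition}[Dynamics of the linear equation]\label{prop:dyn}
There is $\lambda_*>0$ with the following property. Let $f$ be bounded, and let $q$ be a bounded mild solution of $\partial_sq=\Lc q+f$ on $[s_0,s_1]$. Assume that $\lambda(s_0)\le\lambda_*$, and write $\theta(s)=\theta[q(s)]$.

\noindent$(i)$ (The finite dimensional part)
$$\big|\theta'-\Ac\theta-\theta[f]\big|\le C\lambda\|q\|_\lambda .$$

\noindent$(ii)$ (The infinite dimensional and outer parts)
$$[q(s)]_{\lambda(s)}\le Ce^{-\frac\alpha4(s-s_0)}[q(s_0)]_{\lambda(s_0)}+C\int_{s_0}^se^{-\frac\alpha4(s-s')}\big(|\theta(s')|+\|f(s')\|_{\lambda(s')}\big)\,ds' .$$
\end{proposition}

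Lemma \ref{lem:norm} and Proposition \ref{prop:dyn} are proved in Section \ref{s5}.

\section{Proof of the existence result, given the technical results.}\label{s4}

In this section we prove Theorem \ref{th1}. We take $k\ge2$, $\lambda_0=1$ and $\mu=0$. Then $\xi=x/(T-t)^\sigma$ and $\lambda\le e^{-s/4}$. Let $s_0=-\log T$ and $\eta=\frac12\min\{\sigma,\alpha/4\}$.

The eigenvalues of $\Ac$ are integer multiples of $\sigma$. We split $\Pc=\Pc^+\oplus\Pc^-$ and $\theta=\theta^++\theta^-$, where the eigenvalues are nonnegative on $\Pc^+$ and at most $-\sigma$ on $\Pc^-$.

\begin{definition}[The shrinking set]
For $A\ge1$, $\Vc_A(s)$ is the set of $q\in L^\infty$ such that
$$|\theta^+[q]|\le e^{-\eta s},\qquad|\theta^-[q]|\le e^{-\eta s},\qquad [q]_{\lambda(s)}\le Ae^{-\eta s}.$$
\end{definition}

Let $\chi$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $d\in\Pc^+$ with $|d|\le2$, we consider the data
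\begin{equation}\label{data}
u_0(x)=T^{-a}\Big(\chi(|x|)\,U_0(\xi)+T^\eta\chi(|\xi|)\,d(\xi)\Big),\qquad\xi=x/T^\sigma .
\end{equation}
They are smooth and compactly supported. Below, $o(1)$ refers to the limit $s_0\to\infty$ with $A$ fixed.

The function $(\chi(|x|)-1)U_0$ vanishes for $|\xi|\le1$ and is bounded by $CT^\alpha$. By Lemma \ref{lem:norm},
\begin{equation}\label{init}
e^{\eta s_0}\theta(s_0)=d+o(1),\qquad [q(s_0)]_\lambda\le Ce^{-\eta s_0}.
\end{equation}
The affine map $d\mapsto\hat d=e^{\eta s_0}\theta^+(s_0)$ is thus close to the identity. We may parametrize the data by $\hat d$ in the closed unit ball of $\Pc^+$. For $A$ large, $q(s_0)\in\Vc_A(s_0)$.

\begin{proposition}[Reduction to a finite dimensional problem]\label{prop:red}
Let $A$ be large, and then $s_0$ large. Assume that $q(s)\in\Vc_A(s)$ on $[s_0,s_1]$.

\noindent$(i)$ We have $|\theta^-|\le\frac12e^{-\eta s}$ and $[q]_\lambda\le\frac A2e^{-\eta s}$ on $[s_0,s_1]$.

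\noindent$(ii)$ If $|\theta^+(s_1)|=e^{-\eta s_1}$, then $\frac{d}{ds}|e^{\eta s}\theta^+|^2>0$ at $s=s_1$.
\end{proposition}

\begin{proof}
Write \eqref{eqq} as $\partial_sq=\Lc q+f$. By Lemma \ref{lem:norm},
$$\lambda\|q\|_\lambda+\|f\|_\lambda\le C\big(A\lambda e^{-\eta s}+A^{\bar p}e^{-\bar p\eta s}+e^{-s/2}\big)=o(1)e^{-\eta s}.$$
Proposition \ref{prop:dyn}$(i)$ gives $\theta'=\Ac\theta+o(1)e^{-\eta s}$. Since $\sigma>\eta$, this and \eqref{init} yield $|\theta^-|=o(1)e^{-\eta s}$. Since $\alpha/4>\eta$ and $|\theta|\le2e^{-\eta s}$, Proposition \ref{prop:dyn}$(ii)$ gives $[q]_\lambda\le Ce^{-\eta s}$ with $C$ independent of $A$. This proves $(i)$. In the situation of $(ii)$, the derivative is at least $2\eta-o(1)$, because $\Ac\ge0$ on $\Pc^+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
The solution exists as long as it stays in $\Vc_A(s)$. Suppose that for every $\hat d$ it leaves this set, at a time $s_*(\hat d)<\infty$. By Proposition \ref{prop:red}, it leaves through $|\theta^+|=e^{-\eta s}$, and it does so transversally. Hence $s_*$ is continuous, and $s_*=s_0$ when $|\hat d|=1$. The map $\hat d\mapsto e^{\eta s_*}\theta^+(s_*)$ is then a continuous retraction of the unit ball onto its boundary, which is impossible.

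So for some $\hat d$ we have $q(s)\in\Vc_A(s)$ for all $s\ge s_0$. This gives \eqref{asy1}, and the origin is a blowup point. For $|x|\ge\rho>0$, \eqref{asy1} implies
$$|u(x,t)|^{p-1}\le C_\rho(T-t)^{-1+\eta(p-1)}.$$
The right-hand side is integrable in time. By Lemma \ref{lem:noblow}, there is no other blowup point.
\end{proof}

\section{Proof of the technical results.}\label{s5}

\subsection{The norm.}
We prove Lemma \ref{lem:norm}.

$(i)$ The function $r=q-P(\lambda\,\cdot)$ satisfies $\|r\|_\Bc\le E\lambda^{M+1}$. Hence $\zeta[q]=\zeta[r]\le CE$. The coefficients of $\Pi r$ in the variable $y$ are $O(E\lambda^{M+1})$. Its coefficient of $\xi^n$ is therefore $O(E\lambda^{M+1-|n|})=O(E\lambda)$. For the last claim, note that $|r|\le C(\|q\|_\infty+|P|)|\xi|^{M+1}$ when $|\xi|\ge1$.

$(ii)$ Apply $(i)$ with $P=T_Mg$, and then with $P=T_M(\theta[q_1]\theta[q_2])$.

$(iii)$ Let $\Theta(\xi,z)=F'(U_0(\xi)+z)-W(\xi)$. Since $F'$ is locally H\"older continuous with exponent $\bar p-1$, we have $\|\Theta(\cdot,q_1)\|_\infty\le C\|q_1\|_\infty^{\bar p-1}$.

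As $U_0$ does not vanish, $\Theta$ is smooth for $|\xi|\le1$ and $|z|$ small, and $\Theta(\xi,0)=0$. Let $P=\theta[q_1]$. On $\{|\xi|\le1\}$, the function $\Theta(\xi,P(\xi))$ has $C^{M+1}$ norm at most $C|P|$. It differs from $\Theta(\xi,q_1)$ by at most $C\zeta[q_1](\lambda\jy)^{M+1}$. The first estimate follows from $(i)$. The second follows from the first, from $(ii)$ and from
$$R(q_1)-R(q_2)=\int_0^1\Theta\big(\xi,tq_1+(1-t)q_2\big)(q_1-q_2)\,dt .$$

\subsection{The finite dimensional part.}
We prove Proposition \ref{prop:dyn}$(i)$. Since $\theta(\xi,s)=(\Pi q)(\xi/\lambda,s)$,
$$\theta'=\big(\tfrac12-\sigma\big)\xi\cdot\nabla\theta+\theta[\Hc q]-a\theta+\theta[Wq]+\theta[f].$$
The operator $\Hc$ preserves $\Pc$, so
$$\theta[\Hc\Pi q]=(1+i\beta)\lambda^2\Delta\theta-\tfrac12\xi\cdot\nabla\theta .$$
Integration by parts against the Gaussian weight shows that $\Pi\Hc$ is bounded on $\Bc$. As in Lemma \ref{lem:norm}$(i)$, this gives $|\theta[\Hc q_-]|\le C\lambda\zeta[q]$. Finally,
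$$|Wq-T_M(W\theta)|\le C\big(|\theta|+\zeta[q]\big)(\lambda\jy)^{M+1},$$
so that $\theta[Wq]=T_M(W\theta)+O(\lambda\|q\|_\lambda)$. Adding these terms proves the claim.

\subsection{The infinite dimensional part.}
Let $G(s)=e^{s(\Hc+\Mc)}$. This semigroup preserves $\Pc$. The next lemma shows that it contracts modulo $\Pc$.

\begin{lemma}\label{lem:G}
For $s\ge0$ and $q\in\Bc$,
$$\dist_\Bc(G(s)q,\Pc)\le Ce^{(K_0-\frac{M+1}2)s}\dist_\Bc(q,\Pc).$$
\end{lemma}

\begin{proof}
Since $G(s)\Pc\subset\Pc$, it is enough to obtain the bound with $\|q\|_\Bc$ on the right. Let $\|q\|_\Bc=1$. By Lemma \ref{lem:dom},
$$|G(s)q(y)|\le Ce^{K_0s}\langle e^{-s/2}y\rangle^{M+1}.$$
This settles the case $s\le1$.

Duhamel's formula gives $\|\nabla G(s)q\|_\Bc\le Cs^{-1/2}$ for $s\le1$. Moreover $\partial^nG(s)=e^{-|n|s/2}G(s)\partial^n$. Hence the derivatives of $G(1)q$ of order at most $M+1$ are bounded in $\Bc$. For $s\ge1$ and $|n|\le M+1$, we deduce that
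$$|\partial^nG(s)q(y)|\le Ce^{(K_0-\frac{|n|}2)s}\langle e^{-s/2}y\rangle^{M+1}.$$
Let $P$ be the Taylor polynomial of degree $M$ of $G(s)q$ at $0$. Then
$$|G(s)q-P|\le Ce^{K_0s}\big(e^{-s/2}|y|\big)^{M+1}.$$
For $|y|\le e^{s/2}$ this is Taylor's formula. For $|y|\ge e^{s/2}$ each of the two terms obeys the bound separately.
\end{proof}

Write $\zeta(s)=\zeta[q(s)]$, and note that $\|q_-\|_\Bc$ is comparable to $\dist_\Bc(q,\Pc)$. Let $r_1\in(0,1)$. We have $Vq=V\theta+Vq_-$, and $|V\theta-T_M(V\theta)|\le C|\theta||\xi|^{M+1}$. For $|\xi|\le r_1$ we use $|V|\le Cr_1$. For $|\xi|\ge r_1$ we use $|q_-|\le\|q\|_\infty+C|\theta|\langle\xi\rangle^M$. This gives
$$\lambda^{-M-1}\dist_\Bc(Vq,\Pc)\le Cr_1\zeta+Cr_1^{-M-1}\big(\|q\|_\infty+|\theta|\big).$$
We now apply Duhamel's formula for $G$ and Lemma \ref{lem:G}. By \eqref{xi} and \eqref{M},
$$\Big(\frac{\lambda(s')}{\lambda(s)}\Big)^{M+1}e^{(K_0-\frac{M+1}2)(s-s')}=e^{(K_0-\sigma(M+1))(s-s')}\le e^{-\frac\alpha2(s-s')}.$$
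Therefore, with $C$ independent of $r_1$,
\begin{equation}\label{zeta}
\zeta(s)\le Ce^{-\frac\alpha2(s-s_0)}\zeta(s_0)+C\int_{s_0}^se^{-\frac\alpha2(s-s')}\Big(r_1\zeta+r_1^{-M-1}\big(\|q\|_\infty+|\theta|\big)+\|f\|_\lambda\Big)ds'.
\end{equation}

\subsection{The outer part.}
Choose $R_0\ge1$ such that $C_\beta|W(\xi)|\le\alpha/4$ for $|\xi|\ge R_0$. Given $r\in(0,1)$, let $\chi_r$ be smooth, with values in $[0,1]$, equal to $1$ on $[r,R_0]$ and supported in $[r/2,2R_0]$. Define
$$\Gamma(\xi)=\exp\Big(K_1\int_0^{|\xi|}\chi_r(\rho)\frac{d\rho}\rho\Big),\qquad\text{so that}\qquad 1\le\Gamma\le(4R_0/r)^{K_1}.$$
Let $m=|W|\mathbf 1_{\{|\xi|\ge r\}}$, and let $\Hc_*$ be as in Lemma \ref{lem:dom}. Then
$$(\partial_s-\Hc_*)\Gamma=\sigma K_1\chi_r\Gamma-(1+\beta^2)\lambda^2\Delta_\xi\Gamma .$$
If $\lambda$ is small enough in terms of $r$, it follows that
$$(\partial_s-\Hc_*+\alpha-C_\beta m)\Gamma\ge\tfrac\alpha2\Gamma .$$
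By the maximum principle, the propagator of $\Hc_*-\alpha+C_\beta m$ has norm at most $Cr^{-K_1}e^{-\alpha(s-s')/2}$ on $L^\infty$.

For $\lambda\le r$ and $|\xi|\le r$ we have $|q|\le C(|\theta|+r^{M+1}\zeta)$. Hence, everywhere,
$$|Wq|\le m|q|+C\big(|\theta|+r^{M+1}\zeta\big).$$
Lemma \ref{lem:dom} gives, with $C$ independent of $r$,
\begin{equation}\label{outer}
\|q(s)\|_\infty\le Cr^{-K_1}\Big(e^{-\frac\alpha2(s-s_0)}\|q(s_0)\|_\infty+\int_{s_0}^se^{-\frac\alpha2(s-s')}\big(|\theta|+r^{M+1}\zeta+\|f\|_\infty\big)ds'\Big).
\end{equation}

Set $n(s)=\zeta(s)+r_1^{-M-2}\|q(s)\|_\infty$. By \eqref{zeta} and \eqref{outer},
$$n(s)\le C'e^{-\frac\alpha2(s-s_0)}n(s_0)+\int_{s_0}^se^{-\frac\alpha2(s-s')}\Big(C\big(r_1+r_1^{-M-2}r^{M+1-K_1}\big)n+C'\big(|\theta|+\|f\|_\lambda\big)\Big)ds',$$
where only $C'$ depends on $r$ and $r_1$. Recall that $M+1>K_1$. We choose $r_1$, and then $r$, so that the coefficient of $n$ in the integral is at most $\alpha/4$. We then choose $\lambda_*$ in terms of $r$. Gronwall's inequality yields Proposition \ref{prop:dyn}$(ii)$.

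\section{Stability of a self-similar solution.}\label{s6}

In this section we prove Theorem \ref{th2}. We take $k=1$ and $H=|\xi|^2$. Then $\lambda$ and $\e=\lambda^2$ are small constants. The pair $(\beta,\delta)$ lies in a neighborhood of $(\beta_0,\delta_0)$ where $k_2$ and $D$ are bounded below by a positive constant.

We write $O_j(E)$ for a function whose Taylor coefficients of order at most $j$ at $\xi=0$ are $O(E)$. The following observation relates these coefficients to $\theta$.

\begin{lemma}\label{lem:jet}
Assume that $\|h\|_\lambda\le1$ and that $\|h\|_{C^L(\{|y|\le1\})}\le C_L$ for every $L$, with derivatives taken in $y$ and $C_L$ independent of $\lambda$. Then $h=\theta[h]+O_8(\e)$.
\end{lemma}

\begin{proof}
On $\{|y|\le1\}$, the function $h_-$ is $O(\lambda^{M+1})$ and is bounded in every $C^L$. By interpolation, its $C^8$ norm is $O(\lambda^M)$. Its derivatives in $\xi$ of order at most $8$ are thus $O(\lambda^{M-8})$, and $M\ge10$.
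\end{proof}

\subsection{Construction of the profile.}
Let $G_0=iU_0$ and $G_1=-aU_0|\xi|^2/v_0$. On radial polynomials, the kernel of $\Ac$ is spanned by $T_MG_0=J(0,1)$ and $T_MG_1=J(|\xi|^2,0)$. Let $\mathcal X$ be the space of bounded radial functions $q$ such that $\theta[q]$ has no component along these two eigenvectors. (For $N=1$, radial means even.)

\begin{lemma}\label{lem:inv}
Let $\lambda$ be small. For every bounded radial $f$, there is a unique $(q,\mu,g)\in\mathcal X\times\R^2$ such that $\Lc q-\mu G_0-gG_1=f$. Moreover $\|q\|_\lambda+|\mu|+|g|\le C\|f\|_\lambda$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop:dyn} to a solution $q$, regarded as constant in time, and let $s_0\to-\infty$. With Lemma \ref{lem:norm}$(ii)$, this gives
\begin{gather*}
[q]_\lambda\le C\big(|\theta|+|\mu|+|g|+\|f\|_\lambda\big),\\
|\Ac\theta-\mu T_MG_0-gT_MG_1|\le C\|f\|_\lambda+C\lambda\big(\|q\|_\lambda+|\mu|+|g|\big).
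\end{gather*}
By Lemma \ref{lem:diag}, the last left-hand side controls $|\theta|+|\mu|+|g|$. This proves the estimate and the uniqueness.

By Lemma \ref{lem:comp}, $(\Hc-a)^{-1}\Lc$ is a compact perturbation of the identity. We have added two real unknowns and two real constraints, so the problem is Fredholm of index zero. Existence follows.
\end{proof}

\noindent\textbf{Step 1: A modified equation.} We first look for $U=U_0+q$ such that
\begin{equation}\label{modif}
\Hc U-(a+i\mu)U+F(U)=gG_1 .
\end{equation}
This is equivalent to
$$\Lc q-\mu G_0-gG_1=-(1+i\beta)\e\Delta_\xi U_0-R(q)+i\mu q .$$
By Lemmas \ref{lem:inv} and \ref{lem:norm}, the contraction principle gives a solution with
\begin{equation}\label{small}
\|q\|_\lambda+|\mu|+|g|\le C\e .
\end{equation}
For $\lambda>0$, the objects $U_0$, $\Delta_\xi U_0$, $W$, $G_0$, $G_1$ and $\theta[\cdot]$ depend continuously on $\lambda$ for the supremum norm. Hence $g$ is a continuous function of $\e$.

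\medskip
\noindent\textbf{Step 2: Choice of $\e$.} Let $\flat<0$ be small, and set
$$\e_*=\frac{4\alpha|\flat|}{k_2+Nk_1}=\frac{(p-1)|\flat|}{2(1+\delta^2)D}.$$
We restrict $\e$ to $[\e_*/2,2\e_*]$, so that $\flat=O(\e)$.

On $\{|y|\le2\}$, $U$ is close to $\kappa$, where $F$ is smooth. By elliptic regularity, Lemma \ref{lem:jet} applies to $q$. Writing $U=\kappa v^{-a}e^{i\varphi}$ near the origin, we obtain
\begin{equation}\label{jet1}
v=1+|\xi|^2+O_8(\e),\qquad\varphi=O_8(\e).
\end{equation}
In these variables, \eqref{modif} reads
\begin{equation}\label{modif2}
v-1-\Lambda v+\e\Nc_1=g\big(|\xi|^2+O_8(\e)\big),\qquad -\mu-\Lambda\varphi+\e\Nc_2=gO_8(\e).
\end{equation}
By \eqref{jet1},
$$\Nc_1=2N(1-\beta\delta)+O_6(\e),\qquad \Nc_2=\Nc_2(1+|\xi|^2,0)+O_6(\e).$$
The first equation in \eqref{modif2} then shows that the Taylor coefficients of $v$ of orders $3$ to $6$ are $O(\e^2)$. The second, with \eqref{idphi}, gives
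\begin{equation}\label{jet2}
\varphi=\varphi(0)+\e\varphi_I+O_6(\e^2),
\end{equation}
where $I$ is the identity matrix.

It follows that $[\Delta v]_2=O(\e^2)$. Every other term of $\Nc_1$ contains a factor $\flat$ or a derivative of $\varphi$, which are $O(\e)$. Hence
$$[\Nc_1(v,\varphi)]_2=[\Nc_1(1+Q_I,\e\varphi_I)]_2+O(\e^2).$$
We take the quadratic part of the first equation in \eqref{modif2}. Since $[v-\Lambda v]_2=0$, \eqref{idB} gives
$$g\,(1+O(\e))=-\e\big(4\alpha\flat+\e(k_2+Nk_1)\big)+O(\e^3).$$
For small $|\flat|$, $g$ is thus positive at $\e_*/2$ and negative at $2\e_*$. We fix $\e$ such that $g=0$. Then
\begin{equation}\label{balance}
4\alpha\flat+\e(k_2+Nk_1)=O(\e^2),\qquad\e=\e_*\big(1+O(|\flat|)\big).
\end{equation}
The function $U$ solves the equation in \eqref{prof}, and it is not constant by \eqref{small}.

\medskip
\noindent\textbf{Step 3: Decay.} The function $\bar u=(1-t)^{-a-i\mu}U(x/\sqrt{1-t})$ solves \eqref{CGL} with $\gamma=0$. By \eqref{small}, $\limsup_{|y|\to\infty}|U|\le C\e$. So for $|x|\ge1/4$ and $t$ close to $1$,
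$$|\bar u|^{p-1}\le \frac{c}{1-t},\qquad c=C\e^{p-1}.$$
Lemma \ref{lem:noblow} gives $|\bar u|\le C(1-t)^{-K_0c}$ near the unit sphere. For small $\e$ we have $K_0c(p-1)<1$. A second application of the lemma then shows that $\bar u$ is bounded near the unit sphere. By interior parabolic regularity, so is $\nabla\bar u$. This is the decay stated in \eqref{prof}, and Theorem \ref{th2}$(i)$ is proved.

\subsection{The spectrum of the linearized operator.}
Let $\Lc_U=\Hc-a-i\mu+F'(U)$ and $S(s)=e^{s\Lc_U}$, acting on $L^\infty$. By \eqref{prof}, the map
\begin{equation}\label{family}
(\varrho,z,\omega)\longmapsto e^{i\omega}(1+\varrho)^{-a-i\mu}U\Big(\frac{y-z}{\sqrt{1+\varrho}}\Big)
\end{equation}
is $C^1$ from a neighborhood of $0\in\R^{N+2}$ into $L^\infty$. The range $\Zc$ of its differential at $0$ is spanned by
$$Z_0=(a+i\mu)U+\tfrac12y\cdot\nabla_yU,\qquad Z_j=\partial_{\xi_j}U\quad(1\le j\le N),\qquad Z_{N+1}=iU .$$
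These functions come from the symmetries of the equation. They are eigenfunctions of $\Lc_U$, with eigenvalues $1$, $\frac12$ and $0$ respectively.

\begin{proposition}\label{prop:spec}
If $|\flat|$ is small, there is a bounded projection $\pi$ of $L^\infty$ onto $\Zc$ such that $\|S(s)(1-\pi)\|\to0$ as $s\to\infty$.
\end{proposition}

\begin{proof}
We complexify the real space $L^\infty(\R^N,\R^2)$. By Lemmas \ref{lem:dom} and \ref{lem:comp}, the essential spectral radius of $S(1)$ is at most $e^{-\alpha}$. The Riesz subspace $E$ associated with the spectrum of modulus at least $1$ is therefore finite dimensional, and it contains $\Zc$. On $E$, the semigroup is the exponential of a matrix whose eigenvalues have nonnegative real part.

It suffices to prove that $E=\Zc$. If this fails, there are an eigenvalue $\nu$ of $\Lc_U$ and a bounded function $h\notin\Zc$ such that
\begin{equation}\label{eig}
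(\Lc_U-\nu)h=Z\in\Zc,\qquad\re\nu\ge0 .
\end{equation}

\smallskip
\noindent\textbf{Step 1: Control by the low modes.} Let $\ell[h]$ be the vector of components of $\theta[h]$ along $J(\xi^n,0)$, $|n|\le2$, and $J(0,1)$. All other eigenvalues of $\Ac$ are at most $-\frac12$. By \eqref{small} and Lemma \ref{lem:norm},
$$\|(\Lc_U-\Lc)h\|_\lambda\le C\e^{\bar p-1}\|h\|_\lambda .$$
For any bounded solution of \eqref{eig}, we apply Proposition \ref{prop:dyn} to $e^{\nu s}h$ and let $s_0\to-\infty$. With $o(1)$ referring to $\e\to0$, we find
$$|(\Ac-\nu)\theta[h]|+\big([h]_\lambda-C|\theta[h]|\big)_+\le C\|Z\|_\lambda+o(1)\|h\|_\lambda .$$
Since $\re\nu\ge0$, it follows that
\begin{equation}\label{low}
\|h\|_\lambda\le C\big(|\ell[h]|+\|Z\|_\lambda\big).
\end{equation}
Taking $Z=0$, we also see that every eigenvalue with $\re\nu\ge0$ satisfies $|\nu|\le2$.

\smallskip
\noindent\textbf{Step 2: Normalization.} Near the origin, write $h=U(-aX/v+iY)$. The functions $Z_0$, $Z_j$ and $Z_{N+1}$ correspond to the pairs
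\begin{equation}\label{Zpairs}
(\Lambda v-v,\ \mu+\Lambda\varphi),\qquad(\partial_jv,\ \partial_j\varphi),\qquad(0,1).
\end{equation}
By elliptic regularity, Lemma \ref{lem:jet} applies to normalized eigenfunctions. So \eqref{low} and \eqref{jet1} give $\|Z_j\|_\lambda\le C$ for $0\le j\le N+1$.

The values $(X(0),\nabla X(0),Y(0))$ of the pairs \eqref{Zpairs} form a matrix with bounded inverse. After subtracting an element of $\Zc$ from $h$ and rescaling, we may assume that
$$X(0)=0,\qquad\nabla X(0)=0,\qquad Y(0)=0,\qquad\|h\|_\lambda=1 .$$
Let $(X_Z,Y_Z)$ be the pair corresponding to $Z$, and let $\dot\Nc_j$ be the differential of $\Nc_j$ at $(v,\varphi)$, applied to $(X,Y)$. Then \eqref{eig} reads
\begin{equation}\label{eig2}
(\nu-1+\Lambda)X=\e\dot\Nc_1-X_Z,\qquad(\nu+\Lambda)Y=\e\dot\Nc_2-Y_Z .
\end{equation}
By Lemma \ref{lem:jet}, $(X,Y)=O_8(1+\|Z\|_\lambda)$. We evaluate both equations at $0$, and also the gradient of the first. This gives $\|Z\|_\lambda\le C\e(1+\|Z\|_\lambda)$, hence $\|Z\|_\lambda\le C\e$.

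By \eqref{Zpairs} and \eqref{jet1}, the Taylor coefficients of $X_Z$ of orders $3$ to $6$ are then $O(\e^2)$. So are those of $Y_Z$ of orders $1$ to $6$. In addition $[X_Z]_2=0$, because $v$ is even and $[\Lambda v-v]_2=0$.

Write $[X]_2=Q_{\dot B}$, where $\dot B$ is a complex symmetric matrix. By \eqref{low} and Lemma \ref{lem:jet}, we have $C^{-1}\le|\dot B|\le C$.

\smallskip
\noindent\textbf{Step 3: The null modes.} Since $\re\nu\ge0$, comparing Taylor coefficients in \eqref{eig2} gives
$$X=Q_{\dot B}+O_6(\e),\qquad Y=O_6(\e),\qquad\nu\dot B=O(\e).$$
In particular $\nu=O(\e)$. As $\flat$, $\varphi$ and $Y$ are all of size $\e$, we get
$$\dot\Nc_1=2(1-\beta\delta)\tr\dot B+O_4(\e),\qquad
\dot\Nc_2=\frac d{dt}\Big|_{t=0}\Nc_2(1+Q_{I+t\dot B},0)+O_4(\e).$$
We insert this in \eqref{eig2} and use the derivative of \eqref{idphi} with respect to $B$. The coefficients of $X$ of orders $3$ and $4$ are then $O(\e^2)$, and
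$$Y=\e\frac d{dt}\Big|_{t=0}\varphi_{I+t\dot B}+O_4(\e^2).$$
Together with \eqref{jet1} and \eqref{jet2}, this shows that $[\dot\Nc_1]_2$ is the derivative of \eqref{idB} at $B=I$ in the direction $\dot B$, up to $O(\e^2)$. The quadratic part of the first equation in \eqref{eig2} becomes
$$\nu\dot B=-2\e\big(4\alpha\flat+\e(k_2+Nk_1)\big)\dot B-\e^2\big(k_2\dot B+k_1(\tr\dot B)I\big)+O(\e^3).$$
The first term on the right is $O(\e^3)$ by \eqref{balance}. The map $\dot B\mapsto k_2\dot B+k_1(\tr\dot B)I$ is self-adjoint. Its eigenvalues are $k_2+Nk_1$ and, if $N\ge2$, $k_2$. Taking the Hermitian product with $\dot B$, we obtain
$$\re\nu\le-\e^2\min\{k_2,\,k_2+Nk_1\}+O(\e^3)<0 .$$
This contradicts \eqref{eig}.
\end{proof}

\subsection{Nonlinear stability.}
We prove Theorem \ref{th2}$(ii)$. The parameters $\beta,\delta,\gamma$ are now fixed, and constants may depend on them. As in \cite{MeZ,GNZ}, we eliminate the nonnegative modes by changing the blowup parameters. For $P=(T,x_0,\omega)$ and $t<T$, let
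$$\bar u_P(x,t)=e^{i\omega}(T-t)^{-a-i\mu}U\Big(\frac{x-x_0}{\sqrt{T-t}}\Big),\qquad d(t,P)=(T-t)^\alpha\|u(t)-\bar u_P(t)\|_\infty .$$
Fix $s_1\ge2$ such that $\|S(s_1)(1-\pi)\|\le\frac18$.

\begin{lemma}\label{lem:step}
There are $e_*>0$ and $A\ge1$ with the following property. Let $\tau=T-t$, and assume that $e:=d(t,P)+A\tau\le e_*$. Then $u$ exists up to $t'=T-\tau e^{-s_1}$, and $d(\cdot,P)\le Ce$ on $[t,t']$. Moreover there is $P'=(T',x_0',\omega')$ such that
$$\frac{|T'-T|}\tau+\frac{|x_0'-x_0|}{\sqrt\tau}+|\omega'-\omega|\le Ce,\qquad d(t',P')+A(T'-t')\le\frac e2 .$$
\end{lemma}

\begin{proof}
We use the variables \eqref{sim}, centered at $x_0$ and rotated by $e^{-i\omega}$. At the time $t$ we have $w=U+q$, with $\|q\|_\infty=d:=d(t,P)$. By Duhamel's formula and Gronwall's inequality, $w-U=O(d+\tau)$ on a time interval of length $s_1$. At the end of this interval,
$$w=U+S(s_1)q+O(d^{\bar p}+\tau).$$
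In the same variables, the functions $\bar u_{P'}(t')$ form the family \eqref{family}. Choose the point $(\varrho,z,\omega'-\omega)=O(d)$ which the differential of this family maps to $S(s_1)\pi q\in\Zc$. This defines $P'$, and
$$d(t',P')\le(1+O(d))\big(\tfrac18d+o(d)+C\tau\big)\le\tfrac14d+C_1\tau$$
for small $d$, with $C_1$ independent of $A$. Also $T'-t'\le\tau/4$. It remains to take $A\ge4C_1$.
\end{proof}

Fix $T_0>0$ with $AT_0\le e_*/2$. Let $P_0=(T_0,0,0)$, and define
$$\mathcal O=\{u_0\in L^\infty:\ d(0,P_0)<e_*/2\}.$$
This set is open. It meets $C_c^\infty$, because $U$ is continuous and tends to zero at infinity.

For $u_0\in\mathcal O$, we iterate Lemma \ref{lem:step}. We obtain times $t_n$ and parameters $P_n$ with $e_n\le2^{-n}e_*$. For $e_*$ small, the numbers $\tau_n=T_n-t_n$ satisfy
$$\tfrac12e^{-s_1}\tau_n\le\tau_{n+1}\le\tfrac14\tau_n .$$
Hence $e_n\le C\tau_n^\eta$, with $\eta=\log2/(s_1+\log2)$. The parameters $P_n$ converge to some $P=(T,x_0,\omega)$, with $t_n\to T$ and
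$$\frac{|T-T_n|}{\tau_n}+\frac{|x_0-x_{0,n}|}{\sqrt{\tau_n}}+|\omega-\omega_n|\le Ce_n .$$
Since the map \eqref{family} is Lipschitz, $d(t,P)\le Ce_n$ on $[t_n,t_{n+1}]$. This is \eqref{asy2}.

As $U(0)\ne0$, the point $x_0$ is a blowup point. For $|x-x_0|\ge\rho>0$, \eqref{asy2} and \eqref{prof} give
$$|u|\le C_\rho\big(1+(T-t)^{\eta-\alpha}\big).$$
By Lemma \ref{lem:noblow}, there is no other blowup point.

Finally, fix $t$ close to $T$. By continuity of the flow, all data close enough to $u_0$ satisfy $d(t,P)\le C(T-t)^\eta$. Restarting the iteration from $(t,P)$, we see that their blowup time and blowup point are within $C\sqrt{T-t}$ of $T$ and $x_0$. This proves the continuity and completes the proof of Theorem \ref{th2}.

\appendix
\section{Some elementary lemmas.}

Let $\Hc_*=(1+\beta^2)\Delta-\frac12y\cdot\nabla$. The following lemma replaces the maximum principle.

\begin{lemma}[Domination]\label{lem:dom}
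Let $c\in\mathbb C$, and let $q$ be a mild solution, with at most polynomial growth, of $\partial_sq=(\Hc-c)q+g$. Assume that $|g|\le m|q|+f$, where $m\ge0$ is bounded and $f\ge0$. Then $|q|\le z$, where
$$\partial_sz=(\Hc_*-\re c)z+C_\beta(mz+f),\qquad z(s_0)=C_\beta|q(s_0)| .$$
The same holds when the drift term is removed from both $\Hc$ and $\Hc_*$.
\end{lemma}

\begin{proof}
The modulus of the kernel of $e^{t(1+i\beta)\Delta}$ is $C_\beta$ times the kernel of $e^{t(1+\beta^2)\Delta}$. Since
$$e^{s\Hc}q(y)=\big(e^{(1-e^{-s})(1+i\beta)\Delta}q\big)(e^{-s/2}y),$$
we have $|e^{s\Hc}q|\le C_\beta e^{s\Hc_*}|q|$. Insert this in Duhamel's formula and iterate.
\end{proof}

The next lemma is a variant of the nondegeneracy criterion of Giga and Kohn \cite{GK}.

\begin{lemma}[A local bound]\label{lem:noblow}
Let $u$ solve \eqref{CGL} on $[t_0,T)$, with $\|u(t)\|_\infty\le C(T-t)^{-\alpha}$. Assume that $|u|^{p-1}\le m(t)$ on a ball $B(x_1,2\rho)$, where $m$ is continuous on $[t_0,T)$. Then
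$$|u(x,t)|\le C\exp\Big(K_0\int_{t_0}^tm\Big)\qquad\text{on }B(x_1,\rho)\times[t_0,T).$$
\end{lemma}

\begin{proof}
We have
$$|F(u)+\gamma u|\le\big(\sqrt{1+\delta^2}\,m+|\gamma|\big)|u|+C(T-t)^{-\alpha-1}\mathbf 1_{\{|x-x_1|\ge2\rho\}}.$$
By Lemma \ref{lem:dom}, for $x\in B(x_1,\rho)$ and some $c>0$,
$$|u(x,t)|\le C\exp\Big(K_0\int_{t_0}^tm\Big)\Big(1+\int_{t_0}^t(T-t')^{-\alpha-1}e^{-c/(t-t')}dt'\Big).$$
The last integral is bounded, because $t-t'\le T-t'$.
\end{proof}

\begin{lemma}[Compactness]\label{lem:comp}
Let $\re c>0$, and let $\widetilde W$ be a continuous matrix function which tends to zero at infinity. Then $(\Hc-c)^{-1}\widetilde W$ and $e^{\Hc-c+\widetilde W}-e^{\Hc-c}$ are compact operators on $L^\infty$.
\end{lemma}

\begin{proof}
Both operators send $q$ to an integral $\int e^{s(\Hc-c)}(\widetilde Wq_s)\,ds$, over $(0,\infty)$ or $(0,1)$, where $\|q_s\|_\infty\le C\|q\|_\infty$. Since $\|\nabla e^{s\Hc}\|\le Cs^{-1/2}$, the image of the unit ball is uniformly Lipschitz. It is also dominated by
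$$C\int_0^\infty e^{-s\re c}\,e^{s\Hc_*}|\widetilde W|\,ds,$$
which tends to zero as $|y|\to\infty$ by dominated convergence. The Arzel\`a--Ascoli theorem concludes the proof.
\end{proof}

\end{document}
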